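\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\newcommand{\defterm}[1]{\textbf{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\title{Boundary enumeration and the reconstruction of 4-connected planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kelly and Ulam conjectured that every graph with at least three vertices is determined by its vertex-deleted subgraphs. We prove this conjecture for all sufficiently large 4-connected planar graphs, and more generally for all sufficiently large internally 4-connected planar graphs. No assumption is made on vertex degrees or face lengths. First, we show that the deck determines the number of copies of certain large plane subgraphs in which prescribed faces are empty. Second, we show that a counterexample would contain very many such copies. Third, we choose the subgraph so that there can be only a few.
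\end{abstract}
\maketitle

\section{Introduction}

The \defterm{deck} of a graph $G$ is the multiset of isomorphism types of its \defterm{cards} $G-v$, for $v\in V(G)$. The graph is \defterm{reconstructible} if every graph with the same deck is isomorphic to it. Kelly \cite{Kelly} and Ulam \cite{Ulam} conjectured that all graphs with at least three vertices are reconstructible. The conjecture has been checked for graphs with up to 13 vertices \cite{McKay} but is open in general; see \cite{BH,DJKLV} for surveys.

Planar graphs are among the best-known test cases. Kelly reconstructed trees, Giles \cite{Giles} reconstructed outerplanar graphs, and Fiorini and Lauri \cite{FL1,Lauri} reconstructed maximal planar graphs. Bilinski, Kwon and Yu \cite{BKY} proved that planarity can be recognized from the deck, and reconstructed certain 5-connected planar graphs. The planar case as a whole is unsolved \cite{GJST}. To our knowledge, so is the 4-connected planar case, although its analogue for edge-deleted subgraphs was settled in 1982 \cite{FL2}. Each card of a 4-connected planar graph has a unique drawing. The difficulty is that the drawing need not show which face the missing vertex came from, or which vertices were its neighbors.

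In this paper we prove (Theorem~\ref{thm:main}) that \emph{every sufficiently large 4-connected planar graph is reconstructible}. The proof also covers internally 4-connected planar graphs, which may have vertices of degree three. It does not cover small graphs or planar graphs of lower connectivity.

One step of our approach uses a device like the one that Aliste-Prieto, Martin, Wagner and Zamora \cite{AMWZ} used to compare polynomial invariants of trees. To enumerate subtrees $S$ by their boundaries, they count pairs $(S,K)$ with $K$ a subset of the boundary, regard each pair as a larger subtree $S\cup K$, and invert the resulting binomial identities \cite[\S4]{AMWZ}. In their proof of Crew's conjecture, they take two independent alternating sums, one on each side of a partition \cite[\S3]{AMWZ}. We count similar pairs for a subgraph $S$ that is nearly the whole graph, with its faces partitioned into \emph{closed} and \emph{open} ones. The new obstacle is that the term in which $S\cup K$ contains every vertex appears on no card. We choose $S$ so that this term vanishes.

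The proof has three parts.

First, we take an alternating sum over the vertices lying in closed faces. This shows (Theorem~\ref{thm:deck}) that the deck determines the number of copies of $S$ whose closed faces are empty. We call such copies \emph{closed placements}. The proof is in Section~\ref{sec:deck}.

Second, we take another alternating sum, over the ways of filling the open faces. This shows (Theorem~\ref{thm:many}) that a counterexample has very many closed placements of a suitable subgraph. The proof is in Section~\ref{sec:many}.

Third, we show that a closed placement is determined by very little data (Section~\ref{sec:few}). Comparing the two estimates bounds the face lengths of a counterexample and the number of faces of each length, and hence its size (Section~\ref{sec:main}).

Several ingredients have earlier relatives. The second part is a vertex analogue of the inclusion--exclusion arguments of Lov\'asz, M\"uller and Nash-Williams for edge reconstruction \cite{Lovasz,Muller,NW}. Groenland, Johnston, Scott and Tan \cite{GJST} count small subgraphs by the sizes of their neighborhoods in order to recognize connectedness from small cards. The third part starts from the classical fact that an isomorphism of plane graphs propagates from face to face, as in \cite{Weinberg}. We close in Section~\ref{sec:remarks} with some questions that the method leaves open.

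\section{Background}

All graphs are finite and simple. A \defterm{plane graph} is a graph drawn on the sphere without crossings, and its subgraphs inherit the drawing. If a face $f$ is bounded by a cycle, its \defterm{length} $|f|$ is the length of that cycle. We use the following standard facts; see, e.g., \cite{MT}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} A plane graph with at least three vertices is 2-connected if and only if every face is bounded by a cycle.
\item\label{P2} (Whitney.) If two plane graphs are subdivisions of 3-connected graphs, then every isomorphism between them is induced by a homeomorphism of the sphere.
\item\label{P3} Let $C$ be a cycle in a plane graph. Two vertices on the same side of $C$ cannot have three common neighbors on $C$. Two faces on the same side of $C$ cannot be incident with the same three vertices of $C$. (Either would yield a plane drawing of $K_{3,3}$.)
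\end{enumerate}

\subsection{Holes and internal 4-connectivity}

Call a graph \defterm{internally 4-connected} if each of its cards is a subdivision of a 3-connected graph. This is a convenient form of the usual definition, and it is the only form we use. Every 4-connected graph has this property. An internally 4-connected graph is 3-connected, because its cards are 2-connected.

Let $y$ be a vertex of a 3-connected plane graph $G$. The \defterm{hole} of $y$ is the face of $G-y$ that contains $y$. It is bounded by a cycle, whose vertices are exactly the other vertices sharing a face with $y$. Its length is
\begin{equation}\label{eq:hole}
\sum_{f\text{ incident with }y}(|f|-2).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $G$ be an internally 4-connected plane graph.
\begin{enumerate}[label=(\alph*)]
\item The hole of any vertex $y$ is strictly longer than every face incident with $y$.
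\item If a simple closed curve meets the drawing of $G$ only in three vertices, then one of its two sides contains no pair of adjacent vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
No vertex $v$ of degree three lies on a triangle. Otherwise, deleting the neighbor of $v$ off the triangle would leave a card in which a triangle has a vertex of degree two. This cannot happen in a subdivision of a 3-connected graph.

For (a), fix a face at $y$. Either $y$ has at least three other faces, or it has exactly two other faces, each of length at least four. In both cases the other faces contribute at least $3$ to \eqref{eq:hole}.

For (b), let $c$ be one of the three vertices. In $G-c$, any two vertices of degree at least three are joined by three internally disjoint paths, so they cannot lie on opposite sides of the curve. Hence one side contains only vertices of degree two in $G-c$. These have degree three in $G$ and are adjacent to $c$. Two adjacent ones would form a triangle with $c$.
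\end{proof}

\subsection{Counterexamples}

We need one result on reconstruction.

\begin{theorem}[Bilinski--Kwon--Yu \cite{BKY}]
If two graphs with at least three vertices have the same deck and one of them is planar, then so is the other.
\end{theorem}

Suppose that an internally 4-connected planar graph $G$ has the same deck as a graph $G'\not\cong G$. Then $G'$ is planar, and it is internally 4-connected because that is a property of the deck. We call the pair $(G,G')$ a \defterm{counterexample}. Its two members play symmetric roles.

From now on, fix a counterexample with $n$ vertices, together with drawings of $G$ and $G'$. The letter $\Gamma$ denotes either graph. Let
\[
a_j=\text{the number of faces of length at least $j$ in $G$ and $G'$ together},
\]
and let $L$ be the greatest length of a face in either graph. By \ref{P2}, the cards of $G$ and $G'$ can be matched so that corresponding cards are equivalent under homeomorphisms of the sphere.

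\begin{lemma}\label{lem:six}
For each $j$, the graph $G'$ has at most six more faces of length at least $j$ than $G$ does.
\end{lemma}

\begin{proof}
Choose a vertex $x$ of degree at most five in $G'$, and let $G-y$ be the card corresponding to $G'-x$. All but at most five faces of $G'$ are faces of $G'-x$. All but one of the faces of $G-y$ are faces of $G$.
\end{proof}

\section{The deck determines the number of closed placements}\label{sec:deck}

Let $P$ be a 2-connected plane graph that is not a cycle, so that distinct faces of $P$ have distinct boundaries. A \defterm{placement} of $P$ in a plane graph is an isomorphism $\varphi$ from $P$ onto an induced subgraph, such that $\varphi$ is induced by a homeomorphism of the sphere. It takes each face $f$ of $P$ to a face $\varphi(f)$ of that subgraph. The region $\varphi(f)$ is a face of the whole graph exactly when it contains no vertex.

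A \defterm{frame} is a subgraph $H=G-Y$, where $Y$ is an independent set, such that $H$ is 2-connected and is not a cycle. Throughout Sections~\ref{sec:deck}--\ref{sec:few}, we fix a frame $H=G-Y$. A face of $H$ is \defterm{open} if it contains a vertex of $Y$, and \defterm{closed} otherwise. A placement $\varphi$ of $H$ in $\Gamma$ is \defterm{closed} if $\varphi(f)$ is a face of $\Gamma$ for every closed face $f$.

\begin{example}\label{ex:bipyramid}
Consider the bipyramid obtained from a cycle $v_1\cdots v_r$, with $r\ge6$, by adding vertices $a,b$ adjacent to every $v_i$. Delete $Y=\{v_1,v_4\}$. The open faces are the quadrilaterals $av_rbv_2$ and $av_3bv_5$, and the closed faces are the remaining triangles. The frame has the 2-cut $\{a,b\}$, so it has more than one drawing. For this reason we count placements rather than abstract copies.
\end{example}

For $W\subseteq Y$, the graph $G-W$ is also 2-connected and not a cycle, and the closed faces of $H$ are among its faces. Let $\varphi$ be a placement of $H$ in $\Gamma$, and let $y\in Y$ lie in the face $f$ of $H$. A vertex $x$ of $\Gamma$ \defterm{fills} $y$ if $x$ lies in $\varphi(f)$ and its neighbors in $\varphi(H)$ are exactly the images of the neighbors of $y$. All degrees are at least three, so \ref{P3} shows that each $y$ has at most one filler, and that no vertex fills two elements of $Y$.

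\begin{lemma}\label{lem:extend}
A placement $\varphi$ of $H$ extends to a placement of $G-W$ if and only if every vertex of $Y\setminus W$ is filled and these fillers are pairwise nonadjacent. The extension is then unique.
\end{lemma}

\begin{proof}
An extension must send each $y\in Y\setminus W$ to its filler, and $Y$ is independent. This gives necessity and uniqueness.

Conversely, sending each $y\in Y\setminus W$ to its filler gives an isomorphism onto an induced subgraph. To see that it is a placement, add the vertices of $Y\setminus W$ one at a time. Suppose that the map $\psi$ defined so far is a placement. Let the next vertex $y$ lie in the face $g$ of the current graph, inside the open face $f$ of $H$. By \ref{P3}, $g$ is the only face inside $f$ incident with all the neighbors of $y$. So the filler of $y$ lies in $\psi(g)$. Up to homeomorphism, there is only one way to join a point in a disc to given points on its boundary. Hence the enlarged map is again a placement.
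\end{proof}

For $W\subseteq Y$, define
\[
c_\Gamma(W)=\bigl|\{\text{closed placements of $H$ in $\Gamma$ that extend to $G-W$}\}\bigr|.
\]
A placement of all of $G$ in $\Gamma$ is an isomorphism. Therefore
\begin{equation}\label{eq:empty}
c_G(\emptyset)>0\qquad\text{and}\qquad c_{G'}(\emptyset)=0.
\end{equation}

Say that $W$ is \defterm{obstructed} if, for some $j$, more than $a_j$ faces of $G-W$ both have length at least $j$ and contain a vertex of $W$. Informally, deleting $W$ creates more long faces than either $G$ or $G'$ possesses.

\begin{theorem}\label{thm:deck}
If $W\subseteq Y$ is obstructed, then $c_G(W)=c_{G'}(W)$.
\end{theorem}

\begin{proof}
For a placement $\psi$ of $G-W$ in $\Gamma$, let $B(\psi)$ be the set of vertices of $\Gamma$ lying in the images of the closed faces. By the uniqueness in Lemma~\ref{lem:extend}, $c_\Gamma(W)$ is the number of $\psi$ with $B(\psi)=\emptyset$. Thus
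\begin{equation}\label{eq:master}
c_\Gamma(W)=\sum_\psi\ \sum_{K\subseteq B(\psi)}(-1)^{|K|}=\sum_{r=0}^{|W|}(-1)^r\,p_\Gamma(r),
\end{equation}
where $p_\Gamma(r)$ is the number of pairs $(\psi,K)$ with $K\subseteq B(\psi)$ and $|K|=r$.

Suppose that $r<|W|$. Each such pair uses $n-|W|+r$ vertices, so it lies in exactly $|W|-r$ cards of $\Gamma$. Hence
\[
(|W|-r)\,p_\Gamma(r)=\sum_{x\in V(\Gamma)}p_{\Gamma-x}(r),
\]
where the pairs in the plane graph $\Gamma-x$ are defined in the same way. The number $p_{\Gamma-x}(r)$ is invariant under homeomorphisms of the sphere. So $p_G(r)=p_{G'}(r)$.

Suppose that $r=|W|$ and that a pair $(\psi,K)$ exists. Then every vertex of $\Gamma$ outside the image of $\psi$ lies in the image of a closed face. Consequently, every face of $G-W$ that contains a vertex of $W$ is mapped to a face of $\Gamma$. Since $W$ is obstructed, for some $j$ the graph $\Gamma$ has more than $a_j$ faces of length at least $j$, which is impossible. So $p_G(|W|)=p_{G'}(|W|)=0$, and the theorem follows from \eqref{eq:master}.
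\end{proof}

\section{A counterexample has many closed placements}\label{sec:many}

We now compare Theorem~\ref{thm:deck} with \eqref{eq:empty}. Let $D$ be a graph in which loops are allowed. A \defterm{cover} of $D$ is a set of vertices that meets every edge and every loop. For $I\subseteq V(D)$, put
\[
\chi_D(I)=\sum_{\substack{J\subseteq I\\ J\text{ a cover of }D}}(-1)^{|J|}.
\]
The second paragraph of the next proof is the standard kernel argument for vertex covers; see \cite{Damaschke}.

\begin{lemma}\label{lem:kernel}
For $k\ge1$, at most $\binom{k^2+k}{k}$ sets $I$ of size $k$ satisfy $\chi_D(I)\ne0$.
\end{lemma}

\begin{proof}
Let $S$ be the union of all inclusion-minimal covers of size at most $k$. Suppose that $|I|=k$ and $i\in I\setminus S$. Every cover contained in $I$ contains a minimal cover, and that minimal cover avoids $i$. So adding or removing $i$ is a sign-reversing involution on the covers contained in $I$, and $\chi_D(I)=0$. It therefore suffices to show that $|S|\le k^2+k$.

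We may assume that $D$ has a cover $A$ of size at most $k$. Let $v\in S\setminus A$, and let $J$ be a minimal cover of size at most $k$ that contains $v$. There is no loop at $v$, so minimality provides a neighbor $u$ of $v$ with $u\notin J$. Then $u\in A$, and all the neighbors of $u$ lie in $J$. Thus $v$ is adjacent to a vertex of $A$ that has at most $k$ neighbors. There are at most $k^2$ such vertices $v$.
\end{proof}

\begin{theorem}\label{thm:many}
Suppose that $Y$ is partitioned into sets $Y_1,\dots,Y_N$ such that every nonempty union of these sets is obstructed. If $k\geq1$ and $N\ge2k(k+1)$, then $H$ has at least $2^k$ closed placements in $G$ and $G'$ together.
\end{theorem}

\begin{proof}
For $J\subseteq[N]=\{1,\dots,N\}$, write $Y_J=\bigcup_{i\in J}Y_i$. For a closed placement $\varphi$, define a graph $D(\varphi)$ on $[N]$ as follows. Put a loop at $i$ if some vertex of $Y_i$ is not filled. Join $i$ to $i'$, allowing $i=i'$, if the filler of a vertex of $Y_i$ is adjacent to the filler of a vertex of $Y_{i'}$. By Lemma~\ref{lem:extend}, $\varphi$ extends to $G-Y_J$ exactly when $J$ is a cover of $D(\varphi)$.

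Hence, for every $I\subseteq[N]$,
\[
\sum_{\varphi\text{ in }G}\chi_{D(\varphi)}(I)-\sum_{\varphi\text{ in }G'}\chi_{D(\varphi)}(I)
=\sum_{J\subseteq I}(-1)^{|J|}\bigl(c_G(Y_J)-c_{G'}(Y_J)\bigr),
\]
where the sums on the left run over closed placements. On the right, the terms with $J\ne\emptyset$ vanish by Theorem~\ref{thm:deck}, and the term $J=\emptyset$ is nonzero by \eqref{eq:empty}.

So for each set $I$ of size $k$, some closed placement $\varphi$ has $\chi_{D(\varphi)}(I)\ne0$. By Lemma~\ref{lem:kernel}, the number of closed placements is at least
\[
\binom Nk\Big/\binom{k^2+k}{k}=\prod_{i=0}^{k-1}\frac{N-i}{k^2+k-i}\ge2^k.\qedhere
\]
\end{proof}

\section{Upper bounds for the number of closed placements}\label{sec:few}

Let $\Omega$ be the open subset of the sphere obtained by removing the open faces of $H$ together with their boundaries. We say that two placements \defterm{agree} on a face if they agree on its boundary.

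\begin{lemma}\label{lem:propagate}
If two closed placements of $H$ in $\Gamma$ agree on a closed face, then they agree on every closed face in the same component of $\Omega$.
\end{lemma}

\begin{proof}
Two closed faces in the same component are joined by a curve in $\Omega$ that avoids the vertices. So it suffices to consider closed faces $f,g$ with a common edge $e$. Suppose that $\varphi$ and $\varphi'$ agree on $f$. Then $\varphi(g)$ and $\varphi'(g)$ both equal the face of $\Gamma$ across $\varphi(e)$ from $\varphi(f)$. An isomorphism between two cycles is determined by its values on the ends of one edge, so $\varphi$ and $\varphi'$ agree on $g$.
\end{proof}

\begin{proposition}\label{prop:connected}
Suppose that $\Omega$ is connected, that every edge of $H$ lies on a closed face, and that some closed face $F_0$ has length at least $j$. Then $H$ has at most $2La_j$ closed placements in $G$ and $G'$ together.
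\end{proposition}

\begin{proof}
By Lemma~\ref{lem:propagate}, a closed placement is determined by its restriction to $F_0$. There are at most $a_j$ choices for the image of $F_0$, and at most $2L$ ways to map $F_0$ onto each of them.
\end{proof}

Example~\ref{ex:bipyramid} shows that $\Omega$ can be disconnected. The next result deals with that situation.

\begin{proposition}\label{prop:sunflower}
Let $m=|Y|\ge2$, and suppose that no two vertices of $Y$ share a face of $G$, so that the open faces are the holes of the vertices of $Y$. Suppose also that:
\begin{enumerate}[label=(\roman*)]
\item there is a set $Q$ of at most two vertices such that the boundaries of any two of these holes meet exactly in $Q$;
\item no edge on the boundary of one of these holes has both ends in $Q$;
\item each of these holes has length at least $j+1$, and some closed face $F_0$ has length at least $j$.
\end{enumerate}
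Then $H$ has at most $2La_j\,(m+1)^{4a_{j+1}}$ closed placements in $G$ and $G'$ together.
\end{proposition}

\begin{proof}
No edge lies on two holes, so every edge of $H$ lies on a closed face. If $|Q|\le1$, then $\Omega$ is connected and Proposition~\ref{prop:connected} applies.

Now let $Q=\{a,b\}$. The set $\Omega$ has $m$ components $S_1,\dots,S_m$, which we call \emph{sectors}. Index the sectors and the holes $h_1,\dots,h_m$ cyclically so that $h_i$ lies between $S_i$ and $S_{i+1}$. The common boundary of a hole and an adjacent sector is a path from $a$ to $b$. By (ii), this path has an interior vertex.

Let $\varphi$ be a closed placement in $\Gamma$. The $m$ vertices of $\Gamma$ outside $\varphi(H)$ are distributed among the $m$ regions $\varphi(h_i)$. Call $h_i$ \emph{exceptional} if $\varphi(h_i)$ does not contain exactly one vertex. A region containing no vertex is a face of $\Gamma$ of length at least $j+1$, so there are at most $a_{j+1}$ such regions. It follows that at most $a_{j+1}$ regions contain two or more vertices. Thus at most $2a_{j+1}$ holes are exceptional.

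Let $t_i(\varphi)\in\{0,\dots,m\}$ be the number of edges of $\Gamma$ that leave $\varphi(a)$ into $\varphi(h_i)$. The \emph{record} of $\varphi$ consists of its restriction to $F_0$ and the set of pairs $(i,t_i(\varphi))$ for exceptional $h_i$. The number of possible records is at most
\[
2La_j\,\bigl(m(m+1)+1\bigr)^{2a_{j+1}}\le2La_j\,(m+1)^{4a_{j+1}}.
\]
We will show that the record determines the placement.

Suppose that $\varphi\ne\varphi'$ are closed placements in $\Gamma$ with the same record. By Lemma~\ref{lem:propagate}, they agree on the sector containing $F_0$, and in particular on $a$ and $b$. Let $S_p,\dots,S_q$ be a maximal cyclic run of sectors on which they agree. This run omits at least one sector. Let $P$ be the path between $S_q$ and $h_q$.

\medskip
\underline{Claim 1: $t_q(\varphi)\ne t_q(\varphi')$.}
\medskip

Rotate around $\varphi(a)$, starting from the first edge of $\varphi(P)$ and moving away from $\varphi(S_q)$. After $t_q(\varphi)$ intervening edges, we reach the image under $\varphi$ of the first edge of the path between $h_q$ and $S_{q+1}$. The next face of $\Gamma$ is the image of the closed face containing that edge. The same holds for $\varphi'$. If $t_q(\varphi)=t_q(\varphi')$, then the two placements agree on this closed face, and hence on $S_{q+1}$. This contradicts the maximality of the run.

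\medskip
\underline{Claim 2: No interior vertex of $\varphi(P)$ sends an edge into $\varphi(h_q)$.}
\medskip

By Claim~1 and the equality of the records, $h_q$ is not exceptional for either placement. Let $x$ and $x'$ be the unique vertices in $\varphi(h_q)$ and $\varphi'(h_q)$, respectively. Both regions lie along the same side of $\varphi(P)$. So an edge leaving an interior vertex of $\varphi(P)$ on that side enters both regions. The images of $H$ are induced subgraphs, so this edge ends at $x$ and also at $x'$. Thus $x=x'$, and both regions equal the hole of $x$ in $\Gamma$. Then $t_q(\varphi)=t_q(\varphi')$, contrary to Claim~1.

\medskip
The same two claims hold at the other end of the run, for the path $P^-$ between $S_p$ and $h_{p-1}$. The cycle $\varphi(P\cup P^-)$ bounds a disc containing the image of the run, and edges can leave this disc only from $\varphi(a)$ and $\varphi(b)$. Deleting these two vertices therefore separates the interior vertices of $\varphi(P)$ from the images of the other vertices on the boundary of $S_{q+1}$. This is impossible, since $\Gamma$ is 3-connected.
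\end{proof}

\section{Large internally 4-connected planar graphs are reconstructible}\label{sec:main}

We now construct two kinds of frames. The first is obtained by deleting vertices from many different faces, and the second by deleting many vertices from a single face. For the first we need a sunflower lemma for planar graphs.

\begin{lemma}\label{lem:extract}
Let $B$ be a planar bipartite graph with parts $U\neq\emptyset$ and $V$. There are sets $U'\subseteq U$ and $Q\subseteq V$, with $|U'|\ge|U|^{1/3}/26$ and $|Q|\le2$, such that every vertex of $Q$ is adjacent to all of $U'$, and no vertex of $V\setminus Q$ has two neighbors in $U'$.
\end{lemma}

\begin{proof}
Put $r=|U|^{1/3}$, and start with $U_0=U$ and $Q=\emptyset$. As long as $|Q|<2$ and some $v\in V\setminus Q$ has at least $|U_0|/r$ neighbors in $U_0$, add $v$ to $Q$ and replace $U_0$ by the set of those neighbors. When this process stops, $|U_0|\ge r$.

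Set $\Delta=2$ if $|Q|=2$, and $\Delta=|U_0|/r$ otherwise. Every vertex of $V\setminus Q$ has at most $\Delta$ neighbors in $U_0$; when $|Q|=2$, this holds because $B$ contains no $K_{3,3}$. In both cases $\Delta\ge1$ and $|U_0|/\Delta\ge r/2$.

Say that two vertices of $U_0$ \emph{conflict} if they have a common neighbor outside $Q$. The conflicts caused by vertices with exactly two neighbors in $U_0$ form a planar graph, so there are at most $3|U_0|$ of them. Let $e$ be the number of edges between $U_0$ and the vertices of $V\setminus Q$ that have at least three neighbors in $U_0$. Euler's formula gives $e\le2(|U_0|+e/3)$, so $e\le6|U_0|$. These vertices cause at most $e\Delta/2\le3\Delta|U_0|$ conflicts. The conflict graph thus has average degree at most $12\Delta$. By Tur\'an's theorem, it has an independent set $U'$ of size at least $|U_0|/(13\Delta)\ge r/26$.
\end{proof}

\begin{proposition}\label{prop:growth}
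There is an absolute constant $C$ such that every counterexample satisfies
\[
a_j<(a_{j+1}+L)^C\qquad\text{for all }j\ge3.
\]
\end{proposition}

\begin{proof}
Let $C\ge100$, write $M=a_j$ and $K=a_{j+1}$, and suppose that $M\ge(K+L)^C$. Then $K+L\le M^{1/100}$. Also $M\ge3^C$, so by choosing $C$ large we may assume that $M$ exceeds any given absolute constant.

By symmetry, we may assume that $G$ has at least $M/2$ faces of length at least $j$. Fix one of them, $F_0$. The boundaries of these faces form a plane graph with at least $M/2$ faces, and hence with at least $M/4$ vertices. Let $U$ be the set of these vertices that are not on $F_0$. Then $|U|\ge M/4-L\ge M/5$.

Apply Lemma~\ref{lem:extract} to the incidence graph between $U$ and the faces of $G$. The resulting set $U'$ has more than $L$ vertices, so no face is incident with all of them, and the set $Q$ is empty. Thus no two vertices of $U'$ share a face.

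It follows that the holes of the vertices of $U'$ are disjoint regions whose boundaries avoid $U'$. The bipartite graph joining each $y\in U'$ to the boundary vertices of its hole is therefore planar. Apply Lemma~\ref{lem:extract} to this graph. We obtain at least $cM^{1/9}$ vertices whose holes satisfy condition (i) of Proposition~\ref{prop:sunflower}, where $c>0$ is an absolute constant. After discarding at most two of these vertices, condition (ii) holds as well.

Put
\[
k=\lceil M^{1/50}\rceil,\qquad N=2k(k+1),\qquad m=N(K+1)=O(M^{1/20}).
\]
Let $Y$ consist of $m$ of the remaining vertices, and partition it into $N$ sets of size $K+1$. The faces of $H=G-Y$ are the holes of the vertices of $Y$ and the faces of $G$ not incident with $Y$. There are at least three of them, and all are bounded by cycles. So $H$ is a frame by \ref{P1}, and $F_0$ is a closed face.

By Lemma~\ref{lem:basic}(a), each hole has length at least $j+1$. A nonempty union of the $N$ sets has more than $K=a_{j+1}$ vertices, each with its own hole, so it is obstructed. Theorem~\ref{thm:many} and Proposition~\ref{prop:sunflower} now give
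\[
2^k\le2LM(m+1)^{4K}.
\]
The logarithm of the right-hand side is $O(M^{1/100}\log M)$, whereas $k\ge M^{1/50}$. This is a contradiction for large $M$.
\end{proof}

\begin{proposition}\label{prop:length}
There is an absolute constant $L_0$ such that every counterexample satisfies $L\le L_0$.
\end{proposition}

\begin{proof}
We may assume that $L$ is large and, by symmetry, that $G$ has a face $F$ of length $L$. Let $F_0$ be a longest face of $G$ other than $F$, and put $j=|F_0|$. At most one face of $G$ is longer than $j$, so $a_{j+1}\le8$ by Lemma~\ref{lem:six}. Proposition~\ref{prop:growth} then gives
\begin{equation}\label{eq:second}
a_j<(L+8)^C.
\end{equation}

Let $y$ be a vertex on $F$. The boundary of its hole consists of the path obtained from the boundary of $F$ by deleting $y$, together with a second path $P_y$ having the same ends. Since this boundary is a cycle, the interior of $P_y$ avoids $F$. By Lemma~\ref{lem:basic}(a), $P_y$ has at least three edges.

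Choose $\lfloor L/3\rfloor$ vertices on $F$ at pairwise distance at least three along $F$. Since the interior of each $P_y$ avoids $F$, no face other than $F$ is incident with two of them. In particular, they form an independent set, and at most one of them lies on $F_0$. Discard that one if it exists, and call the remaining set $Y$.

We claim that the paths $P_y$, for $y\in Y$, are pairwise disjoint. Their ends are distinct, so a common vertex $c$ of $P_y$ and $P_{y'}$ would lie off $F$. Draw a closed curve from $y$ to $c$ through a face at $y$, from $c$ to $y'$ through a face at $y'$, and from $y'$ back to $y$ through $F$. These three faces are distinct. The curve separates the two arcs of $F$ between $y$ and $y'$, and each arc has two adjacent interior vertices. This contradicts Lemma~\ref{lem:basic}(b), and the claim follows.

Now let $W\subseteq Y$ be nonempty. The face of $G-W$ containing $F$ contains all of $W$. By the claim, it is bounded by a cycle, obtained from the boundary of $F$ by replacing the two edges at each $y\in W$ with $P_y$. Its length is greater than $L$, and $a_{L+1}=0$, so $W$ is obstructed. All other faces of $G-W$ are faces of $G$.

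Taking $W=Y$, we see from \ref{P1} that $H=G-Y$ is 2-connected. It is not a cycle, because it has a face longer than its face $F_0$. So $H$ is a frame with a single open face. In particular, $\Omega$ is a disc and every edge of $H$ lies on a closed face.

Partition $Y$ into singletons, and put $k=\lfloor\sqrt L/4\rfloor$. For large $L$ we have $|Y|\ge\lfloor L/3\rfloor-1\ge2k(k+1)$. Theorem~\ref{thm:many}, Proposition~\ref{prop:connected} and \eqref{eq:second} yield
\[
2^{\lfloor\sqrt L/4\rfloor}\le2L(L+8)^C,
\]
which bounds $L$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a constant $n_0$ such that every internally 4-connected planar graph with at least $n_0$ vertices is reconstructible. In particular, every sufficiently large 4-connected planar graph is reconstructible.
\end{theorem}

\begin{proof}
Let $(G,G')$ be a counterexample with $n$ vertices. By Proposition~\ref{prop:length}, $a_{L_0+1}=0$. By Proposition~\ref{prop:growth}, $a_j<(a_{j+1}+L_0)^C$ for $j=L_0,L_0-1,\dots,3$. Hence the total number $a_3$ of faces is bounded by an absolute constant. On the other hand, $G$ and $G'$ have minimum degree at least three, so Euler's formula shows that each has at least $n/2+2$ faces. Therefore $n$ is bounded.
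\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{Lower connectivity}
The main use of internal 4-connectivity is to ensure that every card has a unique drawing. Without it, the deck does not obviously determine the numbers $p_\Gamma(r)$ in \eqref{eq:master}, because part of a card can be flipped across a 2-cut. Lemma~\ref{lem:basic} also fails for general 3-connected planar graphs. We have not been able to overcome these difficulties.

\begin{question}
Is every sufficiently large 3-connected planar graph reconstructible?
\end{question}

\subsection{The threshold}
The constant $n_0$ is effective but enormous, since the last step of the proof raises to the power $C$ about $L_0$ times. We have made no attempt to optimize it. A different argument would be needed to reach the range accessible by computer.

\subsection{Smaller cards}
Proposition~\ref{prop:connected} and Lemma~\ref{lem:kernel} do not involve the deck. It is therefore natural to try the same method on subgraphs obtained by deleting several vertices. Two new problems arise: these subgraphs need not have unique drawings, and several terms of \eqref{eq:master} are hidden instead of one.

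\begin{question}
For fixed $\ell$, is every sufficiently large 4-connected planar graph determined by the multiset of subgraphs obtained by deleting $\ell$ vertices?
\end{question}

\end{document}
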